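\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\mO}{\mathcal O}
\newcommand{\mP}{\mathcal P}
\newcommand{\mI}{\mathcal I}
\newcommand{\mV}{\mathcal V}
\newcommand{\mU}{\mathcal U}
\newcommand{\mB}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\bG}{\bar{\mathcal G}}
\newcommand{\B}{\mathbf B}
\newcommand{\Q}{\mathsf Q}
\newcommand{\na}{\nabla}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

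\title{Derivation of the Caflisch--Luke law for sedimenting suspensions.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the velocity fluctuations of a random suspension of uniformly separated rigid spheres that settle in a container of size $L$ with no-slip walls. All hydrodynamic interactions are kept, and the volume fraction need not be small. Under standard mixing assumptions, the standard deviation of the particle velocities equals $\sqrt{\kappa S_0L}+O(1)$, where $S_0$ is the structure factor at wave number zero and $\kappa>0$ is explicit in terms of the effective viscosity. This proves the divergence predicted by Caflisch and Luke, with its exact constant. It also proves the criterion of Koch and Shaqfeh: the fluctuations stay bounded if and only if $S_0=0$. For hard spheres at equilibrium, we obtain the divergence at every activity, with no mixing assumption.
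\end{abstract}

\noindent\textbf{MSC:} 76T20, 76D07, 35B27, 60G55.

\section{Introduction}

Heavy particles settling in a viscous fluid do not all fall at the same speed. The flow created by one particle decays like the inverse of the distance, so each particle feels the random arrangement of all the others, up to the walls of the vessel. Batchelor \cite{Bat} explained why the mean speed nevertheless remains finite in a large vessel. The size of the \textit{fluctuations} around this mean has been debated for forty years. We recall the main contributions and refer to \cite{GH} for a review.

\begin{itemize}
\item Caflisch and Luke \cite{CL} added up the flows of independent particles, each computed as if it were alone. They found a velocity variance proportional to the size $L$ of the vessel. Experiments such as \cite{NG} did not show this growth, and the prediction became known as the \textit{Caflisch--Luke paradox}.

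\item Koch and Shaqfeh \cite{KS} observed, still in a dilute approximation, that the variance is finite when each particle is surrounded by a net deficit of exactly one particle. This \textit{screening criterion} says that the structure factor vanishes at the origin. Other mechanisms, among them the effect of the walls, were examined by Brenner \cite{Bre}. For concentrated suspensions, Segr\`e et al.\ \cite{Seg} proposed a scaling law involving the structure factor and the effective viscosity.

\item The rigorous study of the many-body problem began with a scalar model of Gloria \cite{Glo}. The work closest to ours is that of Duerinckx and Gloria \cite{DGsed}. In a periodic box, and under a multiscale variance inequality, they proved that the variance is \textit{at most} of order $L$. They also proved that it is bounded under a stronger, hyperuniform, functional inequality, in which particles may be displaced but neither added nor removed.

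\item Recent progress concerns averages. Hillairet and H\"ofer \cite{HH} analysed the mean settling speed of well-separated particles, and G\'erard-Varet and Mecherbet \cite{GVM} the mean flow of a dilute suspension near a wall. Duerinckx and Gloria \cite{DGbat} justified Batchelor's formula and showed that the relative mean settling speed does not depend on the shape of the container.
\end{itemize}

For the fluctuations of the true system, only upper bounds are therefore available. To our knowledge, the variance was not even known to be unbounded for any well-mixed ensemble of fixed volume fraction. The difficulty is that rigid particles react to the surrounding flow by force dipoles, which depend on the whole configuration. Their total contribution to the velocity has the same size $\sqrt L$ as the term computed by Caflisch and Luke, and it opposes that term. The energy estimate only bounds it by $O(L)$.

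\subsection{Model and assumptions}

The radius of the particles and the viscosity of the fluid are equal to one. Fix $0<\delta\le1$, and call a subset of $\R^3$ \textit{admissible} if its points are at mutual distance at least $2(1+\delta)$. Let $\mP$ be a random admissible set, $B_x:=B(x,1)$ and $\mI:=\bigcup_{x\in\mP}B_x$.

The container is $\mO_L:=L\mO$, where $\mO$ is a smooth bounded domain of volume one that contains the origin. It holds the particles whose centers lie in $\mO_L$ at distance at least $1+\delta$ from the wall. We call $\mP_L$ the set of these centers and $\mI_L$ the union of the corresponding balls. Gravity acts along a unit vector $e$. As in \cite{DGbat}, the velocity solves
\begin{equation}\label{main}
\left\{\begin{aligned}
-\Delta u_L+\na p_L=0,\quad \dv u_L&=0&&\text{in }\mO_L\setminus\overline{\mI_L},\\
u_L&=V_x+\omega_x\times(\cdot-x)&&\text{in }B_x,\ x\in\mP_L,\\
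u_L&=0&&\text{on }\partial\mO_L.
\end{aligned}\right.
\end{equation}
Writing $D$ for the symmetric gradient and $n$ for the outer normal to $B_x$, the vectors $V_x,\omega_x$ are fixed by
\[
\int_{\partial B_x}(2D(u_L)-p_L\Id)n=-\frac{4\pi}3e,\qquad
\int_{\partial B_x}n\times(2D(u_L)-p_L\Id)n=0 .
\]
The mean and the variance of the particle velocities are
\[
\bar V_L:=\frac{\E\sum_{x\in\mP_L}V_x}{\E\,\sharp\mP_L},\qquad
\sigma_L^2:=\frac{\E\sum_{x\in\mP_L}|V_x-\bar V_L|^2}{\E\,\sharp\mP_L}.
\]

\noindent\textbf{Assumptions.} The first one is statistical homogeneity:
\begin{equation}\tag{H1}\label{H1}
\mP\text{ is stationary and ergodic, with volume fraction }\lambda:=\E\,1_\mI(0)>0 .
\end{equation}
The second one is the multiscale variance inequality used in \cite{DGsed,DGquant}. For a random variable $X=X(\mP)$, let $\osc_{y,\ell}X$ be the essential oscillation of $X$ over the configurations that agree with $\mP$ outside $B(y,\ell)$. We assume that, for all $X$,
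\begin{equation}\tag{H2}\label{H2}
\operatorname{Var}X\le\E\int_0^\infty\!\!\int_{\R^3}(\osc_{y,\ell}X)^2\,dy\,\varpi(\ell)\,d\ell,
\end{equation}
where $\varpi$ is bounded, nonincreasing, and decays faster than any power. The third one concerns the covariance $c(x):=\operatorname{Cov}(1_\mI(x),1_\mI(0))$:
\begin{equation}\tag{H3}\label{H3}
\int_{\R^3}(1+|x|^2)|c(x)|\,dx<\infty .
\end{equation}
The \textit{structure factor at the origin} $S_0\ge0$ is then defined by $\int c=\frac{4\pi}3\lambda S_0$. It would be equal to one for independent point particles.

These assumptions hold for hard-core Poisson processes and for the random parking process, see \cite{DGcons,SPY}. The latter is a dense packing and has $S_0>0$. Section \ref{sec:relaxed} deals with ensembles for which no mixing is known.\medskip

\noindent\textbf{Aim of the study.} Our starting point is the method used by Girodroux-Lavigne \cite{GL} for dilute suspensions of micro-swimmers. There, the forces exerted by the particles are carried by an explicit sum of one-particle flows. What is left solves a problem for \textit{passive} rigid particles, and is controlled by a Bogovskii duality argument and a Calder\'on--Zygmund estimate.

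We apply this splitting to gravity, with one change: the one-particle flows are computed \textit{in the effective fluid}. Let $\B$ be the effective viscosity tensor of the passive suspension, recalled in Theorem \ref{thm:passive}. The sum of these flows is the solution of
\begin{equation}\label{eff}
-\dv(2\B D(v_L))+\na q_L=1_\mI\,e,\quad\dv v_L=0\quad\text{in }\mO_L,\qquad v_L=0\quad\text{on }\partial\mO_L .
\end{equation}
With this choice the remainder is negligible because $L$ is large, and $\lambda$ does not have to be small.\medskip

\noindent\textbf{Main results.} Although $u_L$ and $v_L$ are typically of size $\sqrt L$, their difference stays bounded.

\begin{theorem}\label{thm:1}
Assume \eqref{H1} and \eqref{H2}. There is a constant $C$ such that, for all large $L$,
\[
\E\,\frac1{L^3}\int_{\mO_L}|u_L-v_L|^2\le C .
\]
\end{theorem}

Let $\bar G$ be the Green matrix of system \eqref{eff} in $\mO$, and set
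\[
\Gamma:=\int_\mO\int_\mO|\bar G(x,y)e|^2\,dx\,dy\in(0,\infty).
\]

\begin{theorem}\label{thm:2}
Assume \eqref{H1}, \eqref{H2} and \eqref{H3}. There is a constant $C$ such that, for all large $L$,
\[
\Big|\sigma_L-\sqrt{\tfrac{4\pi}{3}\lambda\,S_0\,\Gamma\,L}\,\Big|\le C .
\]
In particular, $\sigma_L^2\sim\frac{4\pi}3\lambda S_0\Gamma L$ if $S_0>0$, and $\sigma_L$ is bounded if and only if $S_0=0$.
\end{theorem}

\begin{remark}
A constant force is a pressure gradient, so $\E v_L=0$. Theorem \ref{thm:1} thus gives $L^{-3}\int_{\mO_L}|\E u_L|^2\le C$. The mean convection induced by the walls is bounded uniformly in $L$, for every smooth container.
\end{remark}

\noindent\textbf{Paper organization.} Section \ref{sec:split} collects what we need on passive suspensions and defines an approximation of $u_L$. Section \ref{sec:bound} bounds the remainder in the absence of walls. Theorems \ref{thm:1} and \ref{thm:2} are proved in Section \ref{sec:proof} and discussed in Section \ref{sec:comments}. In Section \ref{sec:relaxed} we drop \eqref{H1}--\eqref{H3} and show that $\sigma_L$ is at least of order $\sqrt L$ for equilibrium hard spheres at any activity. Three auxiliary lemmas are proved in the appendices.

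Throughout, $L$ is large. The constants hidden in $\lesssim$ depend only on $\mO$, $\delta$, the law of $\mP$ and the integrability exponents. We write $\|g\|_A$ for the norm in $L^2(A)$, and $\|X\|_q:=(\E|X|^q)^{1/q}$. For a random field $g$ we set
\[
[g](x):=\|g\|_{B_x},\qquad\|g\|_{p,q}:=\Big(\int_{\R^3}\|[g](x)\|_q^p\,dx\Big)^{1/p}.
\]
Finally, $\rho$ is a smooth radial probability density supported in $B_0$, $d(x):=\operatorname{dist}(x,\partial\mO_L)$, and $\Sigma_t:=\{x\in\mO_L:d(x)<t\}$.

\section{Splitting of the solution $\boldsymbol{u_L}$}\label{sec:split}

We work in two settings: $\mU=\mO_L$ with the particles $\mI_L$, and $\mU=\R^3$ with the particles $\mI$. In the first one, $H$ denotes $H^1_0(\mO_L)^3$, whose elements are extended by zero. In the second one, $H:=\{z\in L^6(\R^3)^3:\na z\in L^2\}$. Let $\mV\subset H$ consist of the divergence-free fields that are rigid in each particle, and let $a(z,\phi):=2\int D(z):D(\phi)$. Recall that $a(z,z)=\|\na z\|_\mU^2$ for $z\in\mV$.

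For $f\in L^2$ with bounded support, define $\G f\in\mV$ by
\[
a(\G f,\phi)=\int f\cdot\phi\quad\text{for all }\phi\in\mV .
\]
Let $\bG f\in H$ be the solution of the effective system \eqref{eff} in $\mU$ with force $f$. Both operators are symmetric, and we add an index $L$ when we specifically mean $\mU=\mO_L$. Divergence-free fields of $H^1_0(\mO_L)^3$ have zero integral, so
\[
u_L=\G_L(1_{\mI_L}e),\qquad v_L=\bG_L((1_\mI-\lambda)e).
\]

We use two results of Duerinckx and Gloria on passive suspensions: their corrector estimate in dimension three, and their annealed Calder\'on--Zygmund estimate. The extension of the flux inside the particles comes from \cite{Due}.

\begin{theorem}[from \cite{DGquant}]\label{thm:passive}
Assume \eqref{H1} and \eqref{H2}, and let $\mU=\R^3$.

(i) For each trace-free symmetric matrix $E$, there are a random vector field $\psi_E\in H^1_{loc}$, a random symmetric matrix field $J_E\in L^2_{loc}$, a random $3$-tensor field $\zeta_E\in H^1_{loc}$ and a number $b_E$ such that, almost surely,
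\begin{gather*}
\dv\psi_E=0,\qquad D(\psi_E)+E=0\ \text{ in }\mI,\qquad J_E-2(D(\psi_E)+E)\in\R\,\Id\ \text{ outside }\mI,\\
\zeta_{E,ijk}=-\zeta_{E,ikj},\qquad\partial_k\zeta_{E,ijk}=(J_E-2\B E-b_E\Id)_{ij}.
\end{gather*}
Here $\B$ is the symmetric positive definite map on trace-free symmetric matrices given by $E:\B E=\E|D(\psi_E)+E|^2$. Moreover, for all $q<\infty$,
\[
\sup_{x\in\R^3}\E\|(\psi_E,\zeta_E)\|^q_{H^1(B_x)}<\infty .
\]

(ii) Let $g$ be a random square-integrable matrix field that vanishes in $\mI$. Let $z\in\mV$ satisfy $a(z,\phi)=\int g:\na\phi$ for all $\phi\in\mV$. Then $\|\na z\|_{p,q}\lesssim\|g\|_{p,q+1}$ for all $1<p,q<\infty$.
\end{theorem}

The effective system has constant coefficients, and classical elliptic theory applies to it \cite{ADN}. If $\bar w=\bG_Lf$, with pressure $\bar p$ of zero mean, we have after rescaling
\begin{equation}\label{reg}
\|(\na^2\bar w,\na\bar p)\|_{L^p(\mO_L)}+L^{-1}\|(\na\bar w,\bar p)\|_{L^p(\mO_L)}\lesssim\|f\|_{L^p(\mO_L)},\qquad p\in\{2,4\}.
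\end{equation}
In $\R^3$ the first term obeys the same bound, and the fundamental solution is smooth away from the origin and homogeneous of degree $-1$.

The first lemma is the usual Bogovskii--Korn construction, as in \cite{GL}.

\begin{lemma}\label{lem:Pi}
In both settings, there is a linear map $\Pi$ from the divergence-free fields of $H$ to $\mV$, of the form $\Pi z=z-\sum_x\mathsf R_xz$. The sum runs over the particles, $\mathsf R_xz\in H^1_0(B(x,1+\delta))^3$, and $\|\mathsf R_xz\|_{H^1}\lesssim\|D(z)\|_{B_x}$.
\end{lemma}

It is convenient to treat the pressure and the rigidity forces together. At each point, let $\Q$ be the orthogonal projection of $\R^{3\times3}$ onto $\R\,\Id$ in the fluid, and onto the symmetric matrices in the particles. A field $z\in H$ belongs to $\mV$ exactly when $\Q\na z=0$. For a velocity $z$ and a stress $\tau$, we define the pointwise \textit{defect}
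\[
\df(z,\tau):=|\Q\na z|+|(1-\Q)(\tau-2D(z))| .
\]
It does not change when a multiple of $\Id$ is added to $\tau$. If $\df(w,T)=0$, then
\[
T:\na z-\tau:\na w=(T-2D(w)):\Q\na z-(1-\Q)(\tau-2D(z)):\na w ,
\]
and hence
\begin{equation}\label{recip}
|T:\na z-\tau:\na w|\lesssim(|T|+|\na w|)\df(z,\tau).
\end{equation}
A pair with a small defect is close to an exact solution.

\begin{lemma}\label{lem:stab}
Let $z\in H$ and $\tau\in L^2(\mU)$ with $-\dv\tau=f$, and let $w=\G f$.

(i) There is a stress $T$ with $-\dv T=f$, $\df(w,T)=0$ and
\[
\|\na(w-z)\|_\mU+\|T-\tau\|_\mU\lesssim\|\df(z,\tau)\|_\mU .
\]

(ii) If $\mU=\R^3$ and \eqref{H1}--\eqref{H2} hold, then $\|\na(w-z)\|_{p,q}\lesssim\|\df(z,\tau)\|_{p,q+1}$ for $1<p,q<\infty$.
\end{lemma}

Such pairs are produced by the two-scale expansion. Let $(E_\alpha)$ be an orthonormal basis of the trace-free symmetric matrices, write $\psi_\alpha$ for $\psi_{E_\alpha}$ and so on, and sum over repeated indices. Set $\eta:=1$ in $\R^3$, and $\eta:=\min(1,(d-3)_+)$ in $\mO_L$. Given a divergence-free field $h$ on $\mU$ and a stress $\tau=2\B D(h)-\bar p\,\Id$, let
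\begin{equation}\label{hat}
\varphi_\alpha:=\eta\,\rho*(D(h):E_\alpha),\qquad
\hat h:=h+\varphi_\alpha\psi_\alpha,\qquad
\hat\tau_{ij}:=\tau_{ij}+\partial_k(\varphi_\alpha\zeta_{\alpha,ijk}).
\end{equation}
We denote by $K$ the cubes of the unit grid that meet $\mU$, and by $K^*$ the concentric cubes of side $3$. Norms of fields defined on $\mU$ are taken over the intersection with $\mU$. We call $K$ a \textit{wall cube} if $\mU=\mO_L$ and $K$ meets $\Sigma_4$, and a \textit{bulk cube} otherwise. By Theorem \ref{thm:passive}, the variables
\[
\Xi_K:=1+\sum_\alpha\|(\psi_\alpha,\zeta_\alpha)\|_{H^1(K)}
\]
have moments of all orders, bounded uniformly in $K$.

\begin{lemma}\label{lem:two}
We have $\dv\hat\tau=\dv\tau$ and $\|\hat h-h\|_{H^1(K)}+\|\hat\tau-\tau\|_K\lesssim\Xi_K\|\na h\|_{K^*}$. Moreover,
\[
\|\df(\hat h,\hat\tau)\|_K\lesssim
\begin{cases}\Xi_K\|\na h\|_{K^*}&\text{for a wall cube,}\\ \Xi_K\|\na^2h\|_{K^*}&\text{for a bulk cube.}\end{cases}
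\]
\end{lemma}

\subsection{Approximation of $\boldsymbol{u_L}$}\label{sub:app}

We first remove the walls. For $\chi\in C_c^\infty(\R^3)$, let $F:=\chi(1_\mI-\lambda)e$ and define in $\R^3$
\[
u[\chi]:=\G F,\qquad v[\chi]:=\bG F,\qquad m[\chi]:=\E\,u[\chi],
\]
so that
\begin{equation}\label{split}
u[\chi]=v[\chi]+m[\chi]+\theta[\chi]
\end{equation}
with a centered remainder $\theta[\chi]$. A splitting of $\na u$ around the flow of the plain fluid is used in \cite{DGbat} to construct the mean settling speed. Here we need to bound the remainder itself, and this is what requires the effective fluid.

The map $\chi\mapsto m[\chi]$ is linear and bounded from $L^{6/5}$ to $H$, and by stationarity it commutes with translations. Therefore $m[\chi]$ is smooth and
\begin{equation}\label{comm}
\partial^\beta m[\chi]=m[\partial^\beta\chi].
\end{equation}

We now choose $\chi$. Fix $\chi_0\in C_c^\infty(\R^3;[0,1])$ equal to one on $B(0,2)$, and let $R:=L^2$. Let $x_*$ be uniformly distributed in $B(0,R)$ and independent of $\mP$. Set
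\begin{equation}\label{chi}
\chi:=\chi_0\big((\cdot+x_*)/R\big),
\end{equation}
which equals one on $\mO_L$. The random shift will turn bounds on spatial averages into bounds at each point.

Let $u,v,m,\theta$ be the fields in \eqref{split} for this $\chi$, computed at fixed $x_*$. Let $m_1(x):=m(0)+\na m(0)x$, which is divergence-free, and
\[
\vartheta:=u-v-m_1,\qquad h:=v_L-v-m_1 .
\]
The field $h$ solves the effective system in $\mO_L$ with zero force. We define
\begin{equation}\label{uapp}
u_L^{app}:=u-(1-\eta)\vartheta+\hat h=v_L+\eta\vartheta+(\hat h-h).
\end{equation}
The first expression shows that $u_L^{app}$ almost solves the equations in \eqref{main}. The second one shows that it belongs to $H^1_0(\mO_L)^3$ and is close to $v_L$.

\section{Bound of the remainder in the whole space}\label{sec:bound}

In this section we assume \eqref{H1} and \eqref{H2}. The variance inequality implies a similar inequality for higher moments \cite{DGconc}. Together with Minkowski's inequality and the decay of $\varpi$, it gives, for all even integers $q\ge2$,
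\begin{equation}\label{conc}
\|X-\E X\|_q\lesssim\sum_{\ell=1}^\infty\ell^{-9}\Big(\int_{\R^3}\|\osc_{y,\ell}X\|_q^2\,dy\Big)^{1/2}.
\end{equation}
For $X=\int k(1_\mI-\lambda)$, with $k$ deterministic and of bounded support, we have $\osc_{y,\ell}X\le\int_{B(y,\ell+1)}|k|$ and $|X|\le\|k\|_{L^1}$. Thus
\begin{equation}\label{lin}
\Big\|\int k(1_\mI-\lambda)\Big\|_q\lesssim\|k\|_{L^1+L^2},\qquad q<\infty .
\end{equation}

\subsection{Results on the elementary solutions and their sums}

\begin{lemma}\label{lem:lin}
Let $2\le p,q<\infty$ and $\chi\in C_c^\infty(\R^3)$. Then $\|\na v[\chi]\|_{p,q}\lesssim\|\chi\|_{L^p}$. If $|\chi|\le1$, then $\|\na v[\chi](x)\|_q\lesssim1$ for all $x$. If in addition $\chi=1$ on $\mO_L$, then for $x\in\mO_L$,
\[
\|\na v_L(x)\|_q\lesssim1,\qquad\|\na^2(v_L-v[\chi])(x)\|_q\lesssim d(x)^{-3/2}.
\]
\end{lemma}

\begin{proof}
Let $k_1:=|\cdot|^{-2}1_{B_0}\in L^1$ and $k_2:=|\cdot|^{-2}1_{\R^3\setminus B_0}\in L^2$. By \eqref{lin},
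\[
\|\na v[\chi](x)\|_q\lesssim k_1*|\chi|(x)+(k_2^2*\chi^2(x))^{1/2}.
\]
The inequalities of Young and Minkowski give the first two claims.

By \eqref{reg} and Sobolev embeddings,
\[
\|\na\bG_Lf\|_{L^\infty}\lesssim\|\na\bG_Lf\|_{L^6}+\|\na^2\bG_Lf\|_{L^4(\mO_L)}\lesssim\|f\|_{L^2}+\|f\|_{L^4}.
\]
So the kernel of $f\mapsto\na\bG_Lf(x)$ is bounded in $L^2+L^{4/3}\subset L^2+L^1$, and \eqref{lin} gives the third claim.

Each second derivative of $\bG_Lf-\bG f$ solves the homogeneous effective system in $B(x,d(x))$, where its $L^2$ norm is $\lesssim\|f\|_{\R^3}$. By interior regularity, its value at $x$ is $\lesssim d(x)^{-3/2}\|f\|_{\R^3}$. The corresponding kernel thus has $L^2$ norm $\lesssim d(x)^{-3/2}$, and we use \eqref{lin} once more.
\end{proof}

The flow created by a localized force decays like $|x|^{-1}$, so it is not square integrable. This is the origin of the Caflisch--Luke divergence. The difference between the true flow and the effective one, however, is square integrable. Comparisons of this kind are familiar for elliptic equations with random coefficients, see for instance \cite{BGO}.

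\begin{proposition}\label{prop:green}
Let $b$ be a unit vector, $w:=\G(\rho b)$ and $\bar w:=\bG(\rho b)$ in $\R^3$. Then, for $1<q<\infty$,
\[
\|w-\bar w\|_{2,q}+\|\na w\|_{2,q}\lesssim1 .
\]
\end{proposition}

\begin{proof}
We have $|\na^k\bar w(x)|\lesssim(1+|x|)^{-1-k}$, and the associated pressure is square integrable. Let $(z,\tau)$ be the expansion \eqref{hat} of $\bar w$ and of its stress. By Lemma \ref{lem:two}, almost surely $z\in H$, $\tau\in L^2$ and $-\dv\tau=\rho b$. Moreover,
\begin{equation}\label{decay}
\|[z-\bar w](x)\|_q+\|[\na z](x)\|_q\lesssim(1+|x|)^{-2},\qquad\|[\df(z,\tau)](x)\|_{q+1}\lesssim(1+|x|)^{-3}.
\end{equation}
Lemma \ref{lem:stab}(ii) gives $\|\na(w-z)\|_{p,q}\lesssim1$ for $p=\frac65$ and $p=2$. As $w-z\in H$, we have $|w-z|\lesssim|\cdot|^{-2}*|\na(w-z)|$. The Minkowski and Hardy--Littlewood--Sobolev inequalities yield
\[
\|w-z\|_{2,q}\lesssim\|\na(w-z)\|_{6/5,q}\lesssim1 .
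\]
We conclude with \eqref{decay}, since $(1+|x|)^{-2}$ is square integrable.
\end{proof}

\subsection{Results on the remainder $\boldsymbol\theta$}

We first measure the effect of a local change of the configuration, in the spirit of the sensitivity estimates of \cite{Glo,DGsed}. The next lemma is deterministic and holds in both settings.

\begin{lemma}\label{lem:sens}
Let $\G,\G'$ correspond to two admissible configurations that agree outside $B(y,\ell)$. Set $\mB:=B(y,\ell+2)$ and $N(f):=\|f\|_\mB+\|\na\G f\|_\mB$. Then, for all $f,F\in L^2$ with bounded support,
\[
\|\na(\G'-\G)f\|_\mU\lesssim N(f),\qquad\Big|\int F\cdot(\G'-\G)f\Big|\lesssim N(F)N(f).
\]
\end{lemma}

\begin{proof}
Primes refer to the second configuration. Let $w:=\G f$, $w':=\G'f$ and $\res_f(z):=\int f\cdot z-a(w,z)$. This form vanishes on $\mV$, so
\begin{equation}\label{res}
\res_f(z)=\res_f(z-\Pi z)\quad\text{for all divergence-free }z\in H .
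\end{equation}
If $z\in\mV'$, only the particles missing from the second configuration contribute to $z-\Pi z$. This field is thus supported in $\mB$, with $H^1$ norm $\lesssim\|\na z\|_\mB$. Hence
\begin{equation}\label{res2}
|\res_f(z)|\lesssim N(f)\|\na z\|_\mB,\qquad z\in\mV'.
\end{equation}
In the same way, $\|\na(w-\Pi'w)\|_\mU\lesssim N(f)$. For $z:=w'-\Pi'w\in\mV'$ we get
\[
a(z,z)=\res_f(z)+a(w-\Pi'w,z)\lesssim N(f)\|\na z\|_\mU ,
\]
and the first estimate follows. In particular $N'(f)\lesssim N(f)$. Next, since $\int F\cdot w=\int f\cdot\G F$,
\[
\int F\cdot(w'-w)=\res_F(w')-\res'_f(\G F).
\]
We bound the first term by \eqref{res2}, and the second by \eqref{res2} with the two configurations exchanged.
\end{proof}

\begin{proposition}\label{prop:theta}
For all $\chi\in C_c^\infty(\R^3)$ and all even integers $q\ge2$,
\[
\|\na u[\chi]\|_{q,2q}+\|\theta[\chi]\|_{q,q}\lesssim\|\chi\|_{L^q}.
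\]
\end{proposition}

\begin{proof}
We omit $\chi$ from the notation. Let $\tau\in L^2$ be the effective stress of $v$, so that $-\dv\tau=F$ and $\df(0,\tau)\lesssim|\na v|$. Lemmas \ref{lem:stab}(ii) and \ref{lem:lin} give the bound on $\na u$. Since $[\na m]\le\E[\na u]$, we also have $\|\na\theta\|_{q,q}\lesssim\|\chi\|_{L^q}$. By Poincar\'e's inequality, $[\theta]\lesssim|\rho*\theta|+[\na\theta]$, so it remains to bound $\rho*\theta$.

Fix a unit vector $b$. Let $f_x:=\rho(\cdot-x)b$, $w_x:=\G f_x$ and $\bar w_x:=\bG f_x$. By symmetry of the operators, and since $\E v=0$,
\[
b\cdot(\rho*\theta)(x)=X(x)-\E X(x),\qquad X(x):=\int F\cdot(w_x-\bar w_x).
\]
Change the configuration inside $B(y,\ell)$, with $\ell\ge1$. In the notation of Lemma \ref{lem:sens},
\[
X'(x)-X(x)=\int(F'-F)\cdot(w_x-\bar w_x)+\int(F'-F)\cdot(w_x'-w_x)+\int F\cdot(w_x'-w_x).
\]
Here $|F'-F|\le|\chi|1_\mB$, and $\|w_x'-w_x\|_\mB\lesssim\ell\|\na(w_x'-w_x)\|_{\R^3}$ by Sobolev's inequality. Lemma \ref{lem:sens} therefore gives
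\[
\osc_{y,\ell}X(x)\lesssim\ell\,\|A\|_\mB\|W_x\|_\mB,\qquad A:=|\chi|+|\na u|,\quad W_x:=|w_x-\bar w_x|+|\na w_x|+|f_x| .
\]
The right-hand side involves only the original configuration.

Let $\alpha_\ell(y):=\big\|\|A\|_{B(y,\ell+2)}\big\|_{2q}$ and $\beta_\ell(y):=\big\|\|W_0\|_{B(y,\ell+2)}\big\|_{2q}$. Cover $B(0,\ell+2)$ by $O(\ell^3)$ unit balls. The bound on $\na u$ and Proposition \ref{prop:green} give
\[
\|\alpha_\ell\|_{L^q}\lesssim\ell^3\|\chi\|_{L^q},\qquad\|\beta_\ell\|_{L^2}\lesssim\ell^3 .
\]
By \eqref{conc}, H\"older's inequality and stationarity,
\[
\|X(x)-\E X(x)\|_q\lesssim\sum_{\ell\ge1}\ell^{-8}\Big(\int\alpha_\ell(y)^2\beta_\ell(y-x)^2\,dy\Big)^{1/2}.
\]
By Young's inequality, the $L^q(dx)$ norm of the right-hand side is at most
\[
\sum_{\ell\ge1}\ell^{-8}\|\alpha_\ell\|_{L^q}\|\beta_\ell\|_{L^2}\lesssim\|\chi\|_{L^q}.\qedhere
\]
\end{proof}

We return to the choice \eqref{chi}. From now on, expectations include the average over $x_*$.

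\begin{corollary}\label{cor}
Let $q<\infty$. For all $x$ within distance $10$ of $\mO_L$,
\[
\|[\na u](x)\|_q+\|[\vartheta](x)\|_q+\|[\na\vartheta](x)\|_q\lesssim1 .
\]
For $x\in\mO_L$, we have $\|\na h(x)\|_q\lesssim1$ and $\|\na^2h(x)\|_q\lesssim d(x)^{-3/2}$.
\end{corollary}

\begin{proof}
We may take $q$ even. Let $\chi_R:=\chi_0(\cdot/R)$. At fixed $x_*$, the field $\theta$ has the law of $\theta[\chi_R](\cdot+x_*)$. Hence, for every $x$,
\[
\|[\theta](x)\|_q^q\le|B(0,R)|^{-1}\|\theta[\chi_R]\|_{q,q}^q\lesssim1 ,
\]
and the same holds for $\na u$. By \eqref{comm} and Proposition \ref{prop:theta} applied to the derivatives of $\chi_R$, this argument also gives $\|[\na^km](x)\|_q\lesssim R^{1-k}$ for $1\le k\le4$. Sobolev's inequality yields
\[
\|\na m(x)\|_q\lesssim1,\qquad\|\na^2m(x)\|_q\lesssim R^{-1}=L^{-2}.
\]
By Taylor's formula, $\|(m-m_1)(x)\|_q\lesssim1$ for $|x|\lesssim L$. We conclude from Lemma \ref{lem:lin} and the identities $\vartheta=\theta+m-m_1$, $\na\vartheta=\na u-\na v-\na m(0)$ and $\na h=\na(v_L-v)-\na m(0)$.
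\end{proof}

\section{Proof of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:proof}

The errors made by $u_L^{app}$ are concentrated near the wall. An energy estimate would only bound the root mean square of $u_L-u_L^{app}$ by $\sqrt L$, which is the size of $u_L$ itself. We argue instead by duality, as is done for optimal $L^2$ rates in periodic homogenization \cite{Sus}. This requires an estimate near the wall for the dual flow.

\begin{lemma}\label{lem:dual}
Assume \eqref{H1} and \eqref{H2}. There are random variables $(Y_t)_{t\ge1}$, with $\|Y_t\|_4\lesssim1$, for which the following holds. For every $f\in L^2(\mO_L)$, the field $w=\G_Lf$ has a stress $T$ with $-\dv T=f$, $\df(w,T)=0$ and
\[
\|\na w\|_{\Sigma_t}+\|T\|_{\Sigma_t}\le Y_t\sqrt{tL}\,\|f\|_{\mO_L},\qquad t\ge1 .
\]
\end{lemma}

\begin{proof}
Let $\|f\|_{\mO_L}=1$ and $\bar w:=\bG_Lf$, with pressure $\bar p$. For $g\in H^1(\mO_L)$ we have
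\[
\|g\|_{L^4(\Sigma_t)}\lesssim t^{1/4}\big(\|\na g\|_{\mO_L}+L^{-1}\|g\|_{\mO_L}\big).
\]
When $t/L$ is small, this is the trace embedding of $H^1$ into $L^4$ on the surfaces parallel to the wall. Otherwise it is the Sobolev embedding. By \eqref{reg}, we obtain $\|(\na\bar w,\bar p)\|_{L^4(\Sigma_t)}\lesssim t^{1/4}$.

There are $O(tL^2)$ cubes that meet $\Sigma_t$, and $O(L^3)$ cubes in all. So the variables
\[
Z_t:=\Big(\frac1{tL^2}\sum_{K\cap\Sigma_t\ne\emptyset}\Xi_K^4\Big)^{1/4},\qquad Z:=\Big(\frac1{L^3}\sum_K\Xi_K^6\Big)^{1/6}
\]
have bounded fourth moments, and $\max_K\Xi_K\le Z\sqrt L$. Let $(z,\tau)$ be the expansion \eqref{hat} of $\bar w$ and of its stress. Lemma \ref{lem:two}, H\"older's inequality and \eqref{reg} give
\[
\|\na z\|_{\Sigma_t}+\|\tau\|_{\Sigma_t}\lesssim Z_t\sqrt{tL},\qquad\|\df(z,\tau)\|_{\mO_L}\lesssim(Z_4+Z)\sqrt L .
\]
We apply Lemma \ref{lem:stab}(i) and take $Y_t:=C(Z_t+Z_4+Z)$.
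\end{proof}

We shall also use Poincar\'e's inequality in the wall layer. Since $(\mI\setminus\mI_L)\cap\mO_L\subset\Sigma_3$, it gives, for $w\in H^1_0(\mO_L)$,
\begin{equation}\label{layer}
\|w\|_{\mI\setminus\mI_L}\lesssim\|\na w\|_{\Sigma_3},\qquad\int_{\mI\setminus\mI_L}|w|\lesssim L\|\na w\|_{\Sigma_3}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:1}]
By \eqref{uapp} and Lemma \ref{lem:two}, $\|u_L^{app}-v_L\|_K\lesssim\|\vartheta\|_K+\Xi_K\|\na h\|_{K^*}$. Corollary \ref{cor} then gives $\E\|u_L^{app}-v_L\|_{\mO_L}^2\lesssim L^3$. It remains to prove the same bound for $u_L-u_L^{app}$.

Let $\|f\|_{\mO_L}=1$, and let $(w,T)$ be given by Lemma \ref{lem:dual}. Since $\int w=0$ and $\chi=1$ on $\mO_L$,
\[
\int f\cdot u_L=\int_{\mI_L}e\cdot w=\int F\cdot w-\int_{\mI\setminus\mI_L}e\cdot w,\qquad\int f\cdot u_L^{app}=\int_{\mO_L}T:\na u_L^{app}.
\]
The field $u$ is divergence-free and rigid in $\mI_L$, so $T:\na u=2D(w):D(u)$ in $\mO_L$. Let $\hat\tau$ be the expansion of the effective stress of $h$. It is divergence-free in $\mO_L$, so $\int\hat\tau:\na w=0$. The first expression in \eqref{uapp} now gives
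\begin{multline}\label{four}
\int f\cdot(u_L-u_L^{app})=\Big(\int F\cdot w-a(u,w)\Big)-\int_{\mI\setminus\mI_L}e\cdot w\\
+\int_{\mO_L}T:\na((1-\eta)\vartheta)-\int_{\mO_L}(T:\na\hat h-\hat\tau:\na w).
\end{multline}

For the first term we use \eqref{res} in $\R^3$, with the force $F$. Only the particles of $\mP\setminus\mP_L$ that meet $\mO_L$ contribute to $w-\Pi w$. This field is thus supported in $\Sigma':=\{x\in\R^3:d(x)\le4\}$, and its $H^1$ norm is $\lesssim\|\na w\|_{\Sigma_3}$. So the first term is $\lesssim(L+\|\na u\|_{\Sigma'})\|\na w\|_{\Sigma_3}$.

The second term is bounded by \eqref{layer}, and the third one by $C\|T\|_{\Sigma_4}\|\vartheta\|_{H^1(\Sigma_4)}$. For the fourth one we use \eqref{recip}. Set
\begin{align*}
M_4&:=L+\|\na u\|_{\Sigma'}+\|\vartheta\|_{H^1(\Sigma_4)}+\|\df(\hat h,\hat\tau)\|_{\Sigma_4},\\
M_t&:=\|\df(\hat h,\hat\tau)\|_{\Sigma_t\setminus\Sigma_{t/2}},\qquad t=8,16,\dots
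\end{align*}
Neither $M_t$ nor $Y_t$ depends on $f$. Taking the supremum over $f$ in \eqref{four}, we find
\[
\|u_L-u_L^{app}\|_{\mO_L}\lesssim\sum_{t=4,8,\dots}\sqrt{tL}\;Y_tM_t .
\]
By Lemma \ref{lem:two} and Corollary \ref{cor},
\[
\big\|\|\df(\hat h,\hat\tau)\|_K\big\|_4\lesssim\big(1+\operatorname{dist}(K,\partial\mO_L)\big)^{-3/2}.
\]
Minkowski's inequality, together with Corollary \ref{cor} when $t=4$, gives $\|M_t\|_4\lesssim(tL^2\,t^{-3})^{1/2}=L/t$. Therefore
\[
\big(\E\|u_L-u_L^{app}\|_{\mO_L}^2\big)^{1/2}\lesssim\sum_{t=4,8,\dots}\sqrt{tL}\,\|Y_t\|_4\|M_t\|_4\lesssim L^{3/2}\sum_{t=4,8,\dots}t^{-1/2}\lesssim L^{3/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Write $\tn g^2:=L^{-3}\E\|g\|_{\mO_L}^2$ and $s_L:=\tn{v_L}$.\medskip

\noindent$\bullet$ \textit{Reduction to $s_L$.} By Lemma \ref{lem:lin}, $\tn{\na v_L}\lesssim1$, and so $s_L\lesssim L$. We have
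\[
\|\na u_L\|^2_{\mO_L}=\int2\B D(v_L):D(u_L)-\int_{\mI\setminus\mI_L}e\cdot u_L ,
\]
and \eqref{layer} gives $\tn{\na u_L}\lesssim1$.

Let $\Psi:=\na\Delta^{-1}((1_\mI-\lambda)1_{\mO_L})$. Its kernel is $O(|x|^{-2})$, so $\|\Psi(x)\|_4\lesssim1$ by \eqref{lin}. Let $\lambda_L:=L^{-3}\E|\mI_L|=\lambda+O(L^{-1})$. Since $V_x$ is the average of $u_L$ over $B_x$, and $\int u_L=0$,
\[
\lambda_L\bar V_L=L^{-3}\,\E\Big[-\int(\Psi\cdot\na)u_L-\int_{\mI\setminus\mI_L}u_L\Big]=O(1).
\]
By definition, $\sqrt{\lambda_L}\,\sigma_L=\tn{\sum_{x\in\mP_L}(V_x-\bar V_L)1_{B_x}}$. We use Poincar\'e's inequality in each ball, then Theorem \ref{thm:1} and \eqref{layer}. This yields
\[
\sqrt{\lambda_L}\,\sigma_L=\tn{1_{\mI_L}u_L}+O(1)=\tn{1_\mI v_L}+O(1).
\]
The fourth moments of $\Psi$ and $\na v_L$ are bounded, so
\[
\big|\tn{1_\mI v_L}^2-\lambda s_L^2\big|=L^{-3}\Big|\E\int\Psi\cdot\na|v_L|^2\Big|\lesssim s_L .
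\]
Hence $\tn{1_\mI v_L}=\sqrt\lambda\,s_L+O(1)$, and we arrive at
\begin{equation}\label{sigs}
\sigma_L=s_L+O(1).
\end{equation}

\noindent$\bullet$ \textit{Computation of $s_L$.} Let $(\nu_j,f_j)_{j\ge1}$ be the eigenvalues, in increasing order, and the orthonormal eigenfields of the effective Stokes operator in $\mO$. We have $\|\na f_j\|^2_\mO\lesssim\nu_j$. Comparison with the Dirichlet Laplacian by the min-max principle gives $\nu_j\gtrsim j^{2/3}$. In particular
\[
\Gamma=\sum_j\nu_j^{-2}\|e\cdot f_j\|_\mO^2
\]
is finite. It is positive because the $f_j$ span all divergence-free fields of $H^1_0(\mO)^3$. By scaling,
\begin{equation}\label{series}
L^{-1/2}v_L(L\,\cdot)=\sum_j\nu_j^{-1}\xi_L(e\cdot f_j)f_j,\qquad\xi_L(k):=L^{-3/2}\int(1_\mI-\lambda)\,k(\cdot/L).
\end{equation}
For $k\in H^1_0(\mO)$ extended by zero,
\[
\E\,\xi_L(k)^2=\|k\|_\mO^2\int c-\frac12\int c(x)\|k(\cdot+x/L)-k\|_{\R^3}^2\,dx .
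\]
When $k=e\cdot f_j$, the last term is $O(\min(1,\nu_jL^{-2}))$ by \eqref{H3}. Therefore
\[
\Big|s_L^2-L\,\Gamma\int c\Big|\lesssim L\Big(L^{-2}\sum_{j\le L^3}j^{-2/3}+\sum_{j>L^3}j^{-4/3}\Big)\lesssim1 .
\]
Since $\int c=\frac{4\pi}3\lambda S_0$, the theorem follows from \eqref{sigs}.
\end{proof}

\section{Comments on the results}\label{sec:comments}

Suppose that $\mP$ is isotropic, so that $\B$ is a scalar $\mu_{\rm eff}>1$. Let $\Gamma_0$ be the value of $\Gamma$ for the plain fluid, and let $V_S=\frac29$ be the speed of an isolated sphere. For $S_0>0$, Theorem \ref{thm:2} reads
\[
\frac{\sigma_L^2}{V_S^2}\sim27\pi\,\Gamma_0\,\frac{\lambda S_0}{\mu_{\rm eff}^2}\,L .
\]
The computation of Caflisch and Luke corresponds to $S_0=\mu_{\rm eff}=1$. At leading order, the whole effect of the many-body hydrodynamic interactions is the factor $\mu_{\rm eff}^{-2}$, in agreement with the scaling proposed in \cite{Seg}. The walls only enter through $\Gamma_0$, so they do not screen the fluctuations in a container of fixed shape.\medskip

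Theorem \ref{thm:1} also identifies the law of the flow. Assume \eqref{H1}--\eqref{H3}. Suppose that, for each continuous $k$ with compact support, $\xi_L(k)$ converges in law to a centered Gaussian of variance $\|k\|_{\R^3}^2\int c$; see \cite{SPY} for such results. By linearity, the finite sums in \eqref{series} converge in law. By \eqref{lin}, the tail $j>J$ has mean square $\lesssim\sum_{j>J}\nu_j^{-2}$, uniformly in $L$. Thus $L^{-1/2}u_L(L\,\cdot)$ converges in law in $L^2(\mO)$ to the solution of
\[
-\dv(2\B D(\bar u))+\na\bar p=\sqrt{\tfrac{4\pi}3\lambda S_0}\;\xi\,e,\qquad\dv\bar u=0,\qquad\bar u|_{\partial\mO}=0,
\]
where $\xi$ is a white noise.\medskip

Randomly shifted perturbed lattices have $S_0=0$, but they do not satisfy \eqref{H2}. Here is an outline of a screened example within our class; no statement of this paper depends on it. Take the Voronoi tessellation of a random parking process with a large exclusion distance $r$, and let $n_0:=C_0r^{-3}$ with $C_0$ large. Give each edge an independent uniform variable in $[0,1]$. For each oriented face, add the signed sum of these variables to the flux of $n_0x/3$, and round to the nearest integer. Place near the center of each cell as many spheres as its total rounded outflux. This number is $n_0$ times the volume of the cell, minus a bounded sum of rounding errors, and these errors cancel between neighbouring cells. A translation changes $n_0x/3$ by a curl, which only shifts the edge variables modulo one, so the process is stationary. It depends locally on the parking process and on independent variables, and inherits their mixing.\medskip

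Two limitations should be kept in mind, both shared with \cite{DGsed,DGbat}. We need a positive gap between the spheres, although it may be arbitrarily small. Moreover, the law of the positions is prescribed. Theorem \ref{thm:2} says which mixing laws are screened, but not whether the sedimentation dynamics produces one of them.

\section{Relaxed assumptions}\label{sec:relaxed}

The reference model of a well-stirred suspension is the equilibrium distribution of hard spheres. We say that $\mP$ is a \textit{hard-sphere Gibbs process} of activity $\gamma>0$ if the following holds for every bounded Borel set $\Lambda$. Given $\mP\setminus\Lambda$, the set $\mP\cap\Lambda$ is a Poisson process of intensity $\gamma$, conditioned on $\mP$ being admissible.

At large activity such a process is expected to crystallize, and \eqref{H2} cannot be relied on. The divergence still holds, even without stationarity.

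\begin{theorem}\label{thm:3}
Let $\mP$ be a hard-sphere Gibbs process of any activity $\gamma>0$. There is $c_0>0$ such that $\sigma_L\ge c_0\sqrt L$ for all large $L$.
\end{theorem}

The proof uses only the deterministic Lemmas \ref{lem:Pi} and \ref{lem:sens}. We correlate the flow with local particle numbers. The fact that these numbers always fluctuate at equilibrium goes back to Ginibre \cite{Gin}.

\begin{proof}
Let $U_L^2:=L^{-3}\E\|u_L\|^2_{\mO_L}$. The energy identity gives
\begin{equation}\label{energy}
\E\|\na u_L\|_{\mO_L}^2=\E\int_{\mI_L}e\cdot u_L\le L^3U_L .
\end{equation}

\noindent$\bullet$ \textit{A test flow.} Fix a divergence-free $z_0\in C_c^\infty(\mO)^3$ such that $\Phi:=e\cdot z_0$ is not identically zero. Let $f:=L^{-2}\Phi(\cdot/L)e$ and $w:=\G_Lf$. Then
\[
\|f\|_{\mO_L}\lesssim L^{-1/2},\qquad\|\na w\|_{\mO_L}\lesssim L^{1/2},\qquad\|w\|_{L^1}\lesssim L^3 .
\]
The field $\phi:=\Pi(z_0(\cdot/L))$ satisfies $a(\phi,\phi)\lesssim L$ and $a(w,\phi)=\int f\cdot\phi=L\int\Phi^2+O(1)$. By the Cauchy--Schwarz inequality, for every admissible configuration,
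\begin{equation}\label{coerc}
\int\Phi(\cdot/L)\,e\cdot w=L^2a(w,w)\ge L^2\,\frac{a(w,\phi)^2}{a(\phi,\phi)}\gtrsim L^3 .
\end{equation}

\noindent$\bullet$ \textit{Lower bound on $U_L$.} For $y\in20\mathbb Z^3$, let $C_y$ be the cube of side $20$ centered at $y$, and let $\langle\cdot\rangle_y$ be the average over $C_y$. Let $N_y:=\sharp(\mP\cap B(y,5))$, and let $\mathcal F_y$ be the $\sigma$-algebra generated by $\mP\setminus B(y,5)$.

The variable $N_y$ is bounded. A single point in $B(y,1)$ is compatible with any configuration outside $B(y,5)$. So, given $\mathcal F_y$, the events $N_y=0$ and $N_y=1$ both have probability at least $\min(1,\gamma)e^{-\gamma|B(0,5)|}$. Consequently the variables
\[
\chi_y:=\frac{N_y-\E[N_y|\mathcal F_y]}{\operatorname{Var}(N_y|\mathcal F_y)}
\]
are uniformly bounded, with $\E[\chi_y|\mathcal F_y]=0$ and $\E[\chi_yN_y|\mathcal F_y]=1$. They are orthogonal, because $\chi_y$ only depends on the points within distance $9$ of $y$.

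Let $X:=\int f\cdot u_L=\int_{\mI_L}e\cdot w$. By orthogonality,
\begin{equation}\label{up}
\sum_y\Phi(y/L)\,\E[X\chi_y]\lesssim L^{3/2}\|X\|_2\lesssim L^{5/2}U_L .
\end{equation}
We now bound the same sum from below. Take $y$ with $\Phi(y/L)\ne0$, so that $C_y\subset\mO_L$. Let $\mI_L^y,w^y,X^y$ be obtained by deleting the particles centered in $B(y,5)$. They are $\mathcal F_y$-measurable, and
\[
X-X^y=\int_{\mI_L\setminus\mI_L^y}e\cdot w^y+\int_{\mI_L}e\cdot(w-w^y).
\]
Set $r_y:=(1+\|\na u_L\|_{C_y})(L^{-2}+\|\na w\|_{C_y})$. By Lemma \ref{lem:sens} with $F=1_{\mI_L}e$, the last integral is $O(r_y)$, and so is $\|\na(w-w^y)\|_{\mO_L}$. The inequalities of Poincar\'e and Sobolev then give
\[
X=X^y+\tfrac{4\pi}3N_y\,e\cdot\langle w^y\rangle_y+O(r_y),\qquad\langle w^y\rangle_y=\langle w\rangle_y+O(r_y).
\]
We multiply the first identity by $\chi_y$, condition on $\mathcal F_y$, and then use the second one:
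\[
\E[X\chi_y]=\tfrac{4\pi}3\,\E[e\cdot\langle w\rangle_y]+O(\E r_y).
\]
By \eqref{coerc},
\[
\sum_y\Phi(y/L)\,e\cdot\langle w\rangle_y=20^{-3}\int\Phi(\cdot/L)\,e\cdot w+O(L^{-1}\|w\|_{L^1})\gtrsim L^3 .
\]
By the Cauchy--Schwarz inequality and \eqref{energy}, the terms $\E r_y$ add up to $O(L^2(1+U_L^{1/2}))$. Comparing with \eqref{up}, we get
\[
L^3\lesssim L^{5/2}U_L+L^2(1+U_L^{1/2}),
\]
and hence $U_L\gtrsim\sqrt L$.\medskip

\noindent$\bullet$ \textit{Return to the particles.} Let $r:=L^{1/8}$. Cover $\mO_L$ by balls $\mB$ of radius $r$, centered in $\mO_L$, with bounded overlap. Each set $\mB\cap\mO_L$ contains $\gtrsim r^3$ cubes $C_y$. Given the configuration outside the corresponding balls $B(y,5)$, the events $N_y\ge1$ are independent, and their probabilities are bounded below.

By Hoeffding's inequality, all the balls of the covering satisfy $|\mB\cap\mI_L|\gtrsim|\mB|$, except on an event whose probability decays faster than any power of $L$. This event is negligible, since $\|u_L\|_{\mO_L}\lesssim L^{7/2}$ for every configuration and $|\bar V_L|\lesssim L^2$. Outside it, Poincar\'e's inequality gives
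\[
\|u_L-\bar V_L\|_\mB^2\lesssim\|u_L-\bar V_L\|_{\mB\cap\mI_L}^2+r^2\|\na u_L\|_\mB^2 .
\]
We sum over the covering, and use Poincar\'e's inequality in each particle together with \eqref{energy}. Since $\int u_L=0$, we find
\[
U_L^2\le L^{-3}\,\E\|u_L-\bar V_L\|_{\mO_L}^2\lesssim\sigma_L^2+L^{1/4}U_L+1 .
\]
As $U_L\gtrsim\sqrt L$, the last two terms can be absorbed, and $\sigma_L\gtrsim\sqrt L$.
\end{proof}

\appendix

\section{Proof of Lemmas \ref{lem:Pi} and \ref{lem:stab}}

\begin{proof}[Proof of Lemma \ref{lem:Pi}]
Subtract from $z|_{B_x}$ its $L^2(B_x)$ projection onto the rigid motions. By Korn's inequality, the result has $H^1$ norm $\lesssim\|D(z)\|_{B_x}$. Extend it linearly to a field of $H^1_0(B(x,1+\delta))^3$. Its flux through $\partial B_x$ vanishes, so the Bogovskii operator of the shell $B(x,1+\delta)\setminus\overline{B_x}$ removes its divergence. This defines $\mathsf R_xz$. The balls $B(x,1+\delta)$ are disjoint and contained in $\mU$, so $\Pi z\in\mV$.
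\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stab}]
For $z\in H$, let $z_1\in H$ solve $\dv z_1=\dv z$. In $\R^3$ we take $z_1:=\na\Delta^{-1}\dv z$. In $\mO_L$ we use the Bogovskii operator, whose norm is invariant under dilations. Then $z_0:=\Pi(z-z_1)$ belongs to $\mV$. Both $|\dv z|$, everywhere, and $|D(z)|$, in the particles, are controlled by $|\Q\na z|$. Hence
\begin{equation}\label{proj}
\|\na(z-z_0)\|_\mU\lesssim\|\Q\na z\|_\mU .
\end{equation}
For $\phi\in\mV$ we have $a(w,\phi)=\int\tau:\na\phi$ and $\Q\na\phi=0$, so
\begin{equation}\label{err}
a(w-z_0,\phi)=\int g:\na\phi,\qquad g:=2D(z-z_0)+(1-\Q)(\tau-2D(z)).
\end{equation}

(i) Let $\varepsilon:=\|\df(z,\tau)\|_\mU$. The choice $\phi=w-z_0$ gives $\|\na(w-z)\|_\mU\lesssim\varepsilon$. So $g_1:=(1-\Q)(\tau-2D(w))$ has norm $\lesssim\varepsilon$.

The form $\phi\mapsto\int g_1:\na\phi$ on $H$ vanishes on $\mV$. By \eqref{proj}, it is bounded by $C\varepsilon\|\Q\na\phi\|_\mU$. By the Riesz representation theorem, it equals $\int g_2:\na\phi$ for some $g_2=\Q g_2$ of norm $\lesssim\varepsilon$. The stress $T:=\tau-g_1+g_2$ has the required properties.

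(ii) The norm $\|g\|_{p,q}$ is the $L^p$ norm of $x\mapsto g(x+\cdot)$, with values in the UMD space $L^q(\mathbb P;L^2(B_0))$. Riesz transforms are therefore bounded for it \cite{HNVW}, and $\|\na z_1\|_{p,q+1}\lesssim\|\dv z\|_{p,q+1}$. Since $\Pi$ acts locally,
\[
\|\na(z-z_0)\|_{p,q+1}+\|g\|_{p,q+1}\lesssim\|\df(z,\tau)\|_{p,q+1}.
\]
To apply Theorem \ref{thm:passive}(ii) to \eqref{err}, we move $g$ out of the particles. For a matrix $M$, let $\Theta_M$ be a smooth divergence-free matrix field, linear in $M$, equal to $M$ in $B_0$ and supported in $B(0,1+\delta)$. Its rows are the curls of truncated linear fields.

Let $M_x$ be the average of $g$ over $B_x$. For $\phi\in\mV$, the matrix $\na\phi$ is constant in $B_x$, and $\int\Theta_{M_x}(\cdot-x):\na\phi=0$. So $g$ may be replaced in \eqref{err} by
\[
1_{\R^3\setminus\mI}\Big(g-\sum_{x\in\mP}\Theta_{M_x}(\cdot-x)\Big),
\]
whose norm is $\lesssim\|g\|_{p,q+1}$.
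\end{proof}

\section{Proof of Lemma \ref{lem:two}}

\begin{proof}
The identity $\dv\hat\tau=\dv\tau$ follows from the skew-symmetry of $\zeta_\alpha$. We have $\sup_K(|\varphi_\alpha|+|\na\varphi_\alpha|)\lesssim\|\na h\|_{K^*}$, which gives the first estimate. The estimate for wall cubes follows from it, because $\df(\hat h,\hat\tau)\lesssim|\na\hat h|+|\hat\tau+\bar p\,\Id|$.

On a bulk cube, $\eta=1$ and the particles are those of $\mI$. With $r:=D(h)-\rho*D(h)$,
\begin{align*}
\na\hat h&=\varphi_\alpha(E_\alpha+\na\psi_\alpha)+(\na h-D(h))+(r+\psi_\alpha\otimes\na\varphi_\alpha),\\
\hat\tau&=\varphi_\alpha J_\alpha-(\bar p+\varphi_\alpha b_\alpha)\Id+(2\B r+\zeta_\alpha\na\varphi_\alpha).
\end{align*}
The first terms of the two lines do not contribute to the defect, by Theorem \ref{thm:passive}(i). Neither do the second terms, which are a skew-symmetric gradient and an isotropic stress. The third terms are controlled by $\|r\|_K+\sup_K|\na\varphi_\alpha|\lesssim\|\na^2h\|_{K^*}$.
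\end{proof}

\end{document}
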